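\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\Sh}{\mathcal S}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\title[Counting families of curves]{The number of families of curves over a fixed base for large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H10, 32G15, 30F60}
\keywords{Shafarevich problem, holomorphic family, Weil--Petersson metric, large genus}

\begin{document}
\begin{abstract}
We find the large-genus order of growth in the geometric Shafarevich problem.
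A curve of Euler characteristic $-\chi$ carries at most $(g\chi)^{Cg\chi}$
non-isotrivial families of smooth curves of genus $g$, with $C$ universal.
The thrice-punctured sphere carries at least $g^{(2/3-o(1))g}$.
The upper bound rests on a polynomial estimate for the twisting of short
geodesics along a holomorphic curve in moduli space, valid however thin the
base and the fibers are.
\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be a Riemann surface of genus $q$ with $s$ punctures, and suppose
that $\chi=2q-2+s\geq1$. A \emph{family} of genus $g\geq2$ over $Y$ is a proper
holomorphic submersion onto $Y$ with connected fibers of genus $g$. It is
\emph{non-isotrivial} if its fibers are not all isomorphic. Write $\Sh(Y,g)$
for the number of isomorphism classes of non-isotrivial families. Shafarevich
conjectured that this number is finite, and Parshin \cite{Par} and Arakelov
\cite{Ara} proved it. The effective form of the problem asks how large it can be.

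We prove the following.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ with these properties.
\begin{enumerate}
\item For every $Y$ and every $g\geq2$,
\[
 \Sh(Y,g)\leq(g\chi)^{Cg\chi}.
\]
The same bound holds for the number of topological types of families of
genus $g$ over all bases of type $(q,s)$.
\item If $Y$ has a nonconstant holomorphic map to $\CC\setminus\{0,1\}$, then
\[
 \log\Sh(Y,g)\geq\tfrac23\,g\log g-Cg\qquad(g\geq6).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Puncturing the curve $w^{2q+1}=x(x-1)$ gives a base as in (2) of any type with
$s\geq3$. Thus, for fixed $q\geq0$ and $s\geq3$,
\[
 \max_Y\ \log\Sh(Y,g)\asymp g\log g.
\]
Part (1) also shows that Kodaira fibrations of Euler number at most $E$ have
at most $E^{CE}$ diffeomorphism types. We do not determine the leading
constant. We prove no lower bound for $s\leq2$, and we do not claim that (1)
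is sharp in $\chi$.
\end{remark}

Imayoshi--Shiga \cite{IS} gave an analytic proof of finiteness, based on the
Schwarz lemma and the rigidity of monodromy; see also McMullen \cite{McM00}.
Caporaso \cite{Cap} showed that $\Sh(Y,g)$ is bounded in terms of $(g,q,s)$
alone. Heier \cite{Hei} made such a bound explicit by counting components of
Chow varieties. Chow varieties also give Catanese's bound $y^{77y^2}$ for the
number of components of the moduli space of regular surfaces of general type with
$K^2=y$ \cite{Cat}. We know of no earlier bound for $\Sh(Y,g)$ whose logarithm
is subquadratic in $g$, even with a constant depending on $Y$.

Our method comes from Wu's determination of the Weil--Petersson diameter of
moduli space \cite{Wu}. Wu separates the twisting about short curves from the
rest of the motion along a minimizing geodesic. He bounds the twisting in an
integrated sense, using integral twists and collar estimates independent of
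the genus, and so needs no control of the systole along the way. We carry out
this plan for holomorphic curves, with superharmonicity in the role of
minimality. We use Wu's collar estimates but not his main theorems. The
separate treatment of twisting goes back to Minsky \cite{Min}, and our count
by pants decompositions is in the spirit of Guth--Parlier--Young \cite{GPY}.

\subsection*{Strategy on the proof of Theorem~\ref{thm:main}}
A non-isotrivial family is determined by its monodromy, so we count
monodromies. By the Schwarz lemma, a path of bounded length in $Y$ moves the
fiber a bounded Teichm\"uller distance. This is not enough, for two reasons.
A fiber with a very short curve is moved little by very many Dehn twists, and
the diameter of the thin annuli in $Y$ is not bounded in terms of $\chi$.

For a simple closed curve $\gamma$ on the fiber, put
\begin{equation}\label{eq:theta}
 h_\gamma=1/\ell_\gamma,\qquad \vartheta_\gamma(v)=\pi\,dh_\gamma(Jv),
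\end{equation}
where $J$ is the complex structure of Teichm\"uller space $\T_g$. The
one-form $\vartheta_\gamma$ measures twisting about $\gamma$. Given $A\geq2$,
call a piecewise smooth path $p$ in $\T_g$ \emph{$A$-tame} if
\begin{itemize}
\item[(T1)] its Teichm\"uller length is at most $\log A$, or its
Weil--Petersson length is at most $1/10$;
\item[(T2)] $|\int_p\vartheta_\gamma|\leq A$ whenever
$\ell_\gamma\leq1/25$ along all of $p$.
\end{itemize}
In Section~\ref{sec:prelim} we attach a Fenchel--Nielsen domain
$D_P\subset\T_g$ to each topological type $P$ of pants decomposition. The
translates of these domains cover $\T_g$.

\begin{theorem}\label{thm:count}
For all $P,P'$ and $A\geq2$, there are at most $(gA)^{Cg}$ mapping classes
$\psi$ such that an $A$-tame path joins $D_P$ to $\psi D_{P'}$.
\end{theorem}

\begin{theorem}\label{thm:graph}
For every $Y$ and $g$ there is an embedded connected graph $G\subset Y$ with
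at most $C\chi$ edges, whose complementary regions are discs or once-punctured
discs, with the following property. The classifying map of any family of genus
$g$ over $Y$ sends each lift of an edge to a $(g\chi)^C$-tame path.
\end{theorem}

Multiplying the bounds of Theorem~\ref{thm:count} over the edges of $G$ gives
part (1) of Theorem~\ref{thm:main}. Part (2) is a variant of the
Kodaira--Parshin double cover construction.

\subsection*{Strategy on the proof of Theorems~\ref{thm:count} and \ref{thm:graph}}
Intersection numbers determine $\psi$, with few choices, up to twists about
the curves that stay short. The exponents of these twists are recovered from
the integrals of $\vartheta_\gamma$ by Stokes' theorem, because
$d\vartheta_\gamma$ is bounded independently of $g$ and $\ell_\gamma$.

Along a holomorphic curve, $\vartheta_\gamma$ is conjugate to the differential
of the superharmonic function $\pi h_\gamma$. The flux across high levels of
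$h_\gamma$ is at most the flux across a fixed low level, which the Schwarz
lemma controls. This bounds the twisting although $h_\gamma$ is unbounded.
Over a long annulus of $Y$, the monodromy has a nearby fixed point in the
Weil--Petersson completion, and convexity makes the speed decay fast enough to
be integrable.

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects background. Section~\ref{sec:form} estimates
the twisting form, and Section~\ref{sec:count} proves
Theorem~\ref{thm:count}. The flux estimate occupies Section~\ref{sec:flux}.
Section~\ref{sec:annuli} treats long annuli and proves
Theorem~\ref{thm:graph}. Theorem~\ref{thm:main} is deduced in
Section~\ref{sec:proof}.

\section{Notation and background}\label{sec:prelim}

All constants $C,c>0$, and those implicit in $O(\cdot)$, are universal and
may vary between occurrences. Since $g\geq2$, a factor $g^C$ absorbs
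constants. A \emph{curve} on a fiber is an essential simple closed curve,
identified with its geodesic. It is \emph{short} if its length is at most
$1/10$. Short curves are disjoint, so there are at most $3g-3$ of them. A
simple geodesic disjoint from $\gamma$ avoids the standard collar of $\gamma$
\cite[Chapter~4]{Bus}.

\subsection{The two metrics}
We normalize the Teichm\"uller distance as $d_T=\log K$. A holomorphic map
from a hyperbolic surface to $\T_g$ is then $1$-Lipschitz, and so is each
function $\log\ell_\alpha$ on $\T_g$. The Weil--Petersson norm of a harmonic
Beltrami differential is $\|\mu\|^2=\int|\mu|^2dA$. It is at most $C\sqrt g$
times the Teichm\"uller norm. Gradients, Hessians and geodesics in $\T_g$
refer to the Weil--Petersson metric.

We use the following facts \cite{W87,W03,W08}. The metric is K\"ahler and
negatively curved. Two points of $\T_g$ are joined by a unique geodesic, which
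depends smoothly on them, and length functions are convex. In particular,
coning shows that a loop of length $L$ in a convex set bounds a disc of area
at most $L^2$ in that set. The completion is CAT(0). The closed stratum where
a multicurve $\Sigma$ is pinched is convex, it is the metric product of the
completed Teichm\"uller spaces of the complementary components, and its
distance from $X$ is at most
\begin{equation}\label{eq:pinch}
 \Bigl(2\pi\sum_{\alpha\in\Sigma}\ell_\alpha(X)\Bigr)^{1/2}.
\end{equation}

The variation $d\ell_\alpha(\mu)$ is the integral over $\alpha$ of the real
part of $\mu$, evaluated in the direction of $\alpha$. Hence
\begin{equation}\label{eq:first}
 |d\ell_\alpha(\mu)|\leq\ell_\alpha\sup_\alpha|\mu|.
\end{equation}
At points of injectivity radius at least $r$ we have $|\mu|\leq C_r\|\mu\|$,
with $C_r$ depending only on $r$ \cite{Teo}. If $\alpha$ is short, then
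$\|\nabla\sqrt{\ell_\alpha}\|\leq1$ \cite[Proposition~3.6]{Wu}. The vector field
\[
 V_\alpha=\tfrac12\ell_\alpha J\nabla\ell_\alpha
\]
generates the Fenchel--Nielsen twist, and its time-one map is the Dehn twist
$T_\alpha$.

\subsection{Families}
Write $Y=\HH/\Pi$, with its hyperbolic metric. A family gives a monodromy
$\rho:\Pi\to\Mod_g$, defined up to conjugacy, and a $\rho$-equivariant
holomorphic classifying map $F:\HH\to\T_g$. Non-isotrivial families over $Y$
with conjugate monodromies are isomorphic \cite{IS}. Two families have the
same \emph{topological type} if their monodromies are conjugate after an
orientation-preserving identification of the bases. We put
\[
 N=g\chi.
\]

\subsection{Fenchel--Nielsen domains}
There are at most $g^{Cg}$ topological types of pants decomposition. For each,
fix a representative $P$ and a system of seams, which gives coordinates
$(\ell_\alpha,\tau_\alpha)_{\alpha\in P}$. For $\alpha\in P$, fix a dual curve
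$\beta_\alpha$ that meets $\alpha$ once or twice, misses the other curves of
$P$, and winds boundedly relative to the seams. Let $D_P$ be the set of
$X\in\T_g$ such that $P$ contains all short curves of $X$ and
\[
 \ell_\alpha\leq26g,\qquad 0\leq\tau_\alpha<\ell_\alpha\qquad(\alpha\in P).
\]
Buser's construction of a Bers decomposition starts from the short curves
\cite[Chapter~5]{Bus}. Hence the translates of the $D_P$ cover $\T_g$. The
pentagon and hexagon formulas give
\begin{equation}\label{eq:dual}
 \ell_{\beta_\alpha}\leq C\bigl(g+\log^+(1/\ell_\alpha)\bigr)
 \qquad\text{on }D_P.
\end{equation}

Let $O_P$ be the point with all lengths $1/25$ and all twists zero. Reflection
in the seams acts on $\T_g$ as an antiholomorphic isometry $\iota_P$. It
preserves $\ell_\alpha$ for $\alpha\in P$ and fixes the surfaces with zero
twists. Consequently $\iota_P^*\vartheta_\gamma=-\vartheta_\gamma$ for
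$\gamma\in P$, and $\vartheta_\gamma$ vanishes along every path fixed by
$\iota_P$. This includes the geodesic between two fixed points.

\section{Uniform estimates for the twisting form}\label{sec:form}

Throughout this section $\gamma$ is a short curve of length $\ell$, and
$W=\log\cot\ell$.

\subsection{The exterior sum}

\begin{lemma}\label{lem:exterior}
For $z\in\HH$, the sum of $\sech^2d(z,L)$ over the lifts $L$ of $\gamma$ with
$d(z,L)\geq W$ is at most $C\ell^2$.
\end{lemma}

\begin{proof}
This is the packing argument of \cite[Lemma~3.1]{Wu}. The strips of
half-width $W>1$ about the lifts have disjoint interiors. If
$W+j\leq d(z,L)<W+j+1$, the strip about $L$ contains a ball of radius $1/4$
inside $B(z,j+2)$. There are therefore at most $Ce^j$ such lifts. Each
contributes at most $4e^{-2W-2j}\leq C\ell^2e^{-2j}$.
\end{proof}

\begin{proposition}\label{prop:duality}
If $\alpha$ is equal to $\gamma$ or disjoint from it, then
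\[
 \vartheta_\gamma(V_\alpha)=\delta_{\alpha\gamma}+O(\ell_\alpha^2).
\]
\end{proposition}

\begin{proof}
By definition,
$\vartheta_\gamma(V_\alpha)=\pi\ell_\alpha\,
d\ell_\alpha(\nabla\ell_\gamma)/(2\ell^2)$.
Gardiner's formula expresses $\nabla\ell_\gamma$ as a series over the lifts of
$\gamma$, and the term of $L$ has modulus $(2/\pi)\sech^2d(\cdot,L)$. Integrate
along a lift of $\alpha$. If $\alpha=\gamma$, that lift's own term contributes
$2\ell/\pi$. All other lifts are at distance at least $W$. By
Lemma~\ref{lem:exterior} they contribute $O(\ell_\alpha\ell^2)$.
\end{proof}

\subsection{The exterior derivative}

The sign in the next proposition and the order of the remainder are due to
Wolpert \cite{W08}. We derive the estimate from Wu's formula in order to
exhibit a constant independent of $g$.

\begin{proposition}\label{prop:levi}
For every tangent vector $v$,
\begin{equation}\label{eq:levi}
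 -C\|v\|^2\leq\Hess h_\gamma(v,v)+\Hess h_\gamma(Jv,Jv)\leq0.
\end{equation}
Consequently, if $\gamma$ is short along a loop $p$ of Weil--Petersson length
$L$, then
\begin{equation}\label{eq:stokes}
 \Bigl|\int_p\vartheta_\gamma\Bigr|\leq CL^2.
\end{equation}
\end{proposition}

\begin{proof}
Put $r=\sqrt\ell$ and $H(v,v)=\Hess r(v,v)-3r^{-1}dr(Jv)^2$. Then
\[
 \Hess h_\gamma(v,v)=-2r^{-3}H(v,v)+6r^{-4}\bigl(dr(v)^2-dr(Jv)^2\bigr).
\]
The last term changes sign when $v$ is replaced by $Jv$. So it suffices to
show that $0\leq H(v,v)\leq Cr^3\|v\|^2$.

Lift $v$ to the cyclic cover $\{x+iy:0<y<\pi\}/\ell\Z$ of $\gamma$ and write it
as $\overline f\sin^2y$, with $f$ holomorphic. Let $f^\perp$ be $f$ minus its
constant Fourier coefficient. By \cite[Proposition~3.3]{Wu},
\[
 0\leq H(v,v)\leq\frac{2Q}{\pi r},\qquad
 Q=\int_0^\ell\int_0^\pi|f^\perp|^2\sin^4y\,dy\,dx.
\]
Let $Q_{\rm out}$ be the part of $Q$ with $y\notin[2\ell,\pi-2\ell]$. This is
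the region at distance more than $W$ from the core, and $\sin y$ is the
hyperbolic secant of that distance. By Parseval's identity, replacing
$f^\perp$ by $f$ can only increase $Q_{\rm out}$. Unfolding and
Lemma~\ref{lem:exterior} then give $Q_{\rm out}\leq C\ell^2\|v\|^2$.

A positive mode of $f^\perp$ has squared modulus proportional to $e^{-2\xi y}$
with $\xi\geq2\pi/\ell$. For such $\xi$,
\[
 \int_{2\ell}^\pi e^{-2\xi y}\sin^4y\,dy
 \leq C\ell^5e^{-4\xi\ell}
 \leq C\int_0^{2\ell}e^{-2\xi y}\sin^4y\,dy.
\]
Negative modes are handled by $y\mapsto\pi-y$. Thus
$Q\leq CQ_{\rm out}\leq C\ell^2\|v\|^2$, which proves \eqref{eq:levi}.

Up to a constant factor, $d\vartheta_\gamma$ is the $(1,1)$-form associated
with the Hermitian form in \eqref{eq:levi}. Hence
$|d\vartheta_\gamma(v,w)|\leq C\|v\|\|w\|$. The set where $\gamma$ is short is
convex, so \eqref{eq:stokes} follows by coning.
\end{proof}

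\section{Integral twists and the count of tame paths}\label{sec:count}

\subsection{Reference paths}
We first compare Fenchel--Nielsen twisting with $\vartheta_\gamma$. The twist
flow of a long curve can be very fast, so we graft before twisting.

\begin{lemma}\label{lem:reference}
Every $X\in D_P$ is joined to $O_P$ by a path $p$ of Weil--Petersson length at
most $g^C$ with the following property. If $\ell_\gamma(X)\leq1/25$, then
$\ell_\gamma\leq1/25$ along $p$ and $|\int_p\vartheta_\gamma|\leq g^C$.
\end{lemma}

\begin{proof}
Let $(\ell_\alpha,\tau_\alpha)$ be the coordinates of $X$. For $x,t\in[0,1]$,
start with the surface $(\ell_\alpha,x\tau_\alpha)$ and insert a flat cylinder
of height $t$ along each $\alpha\in P$. The resulting point $X_{x,t}$ depends
smoothly on $(x,t)$. Its hyperbolic metric is bounded above by the piecewise
hyperbolic and flat metric; see \cite{McM98}. In particular,
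$\ell_\alpha(X_{x,t})\leq\ell_\alpha$ for $\alpha\in P$.

The two partial derivatives of $X_{x,t}$ are represented by Beltrami
differentials of size $O(g/t)$ supported on the cylinders. These have total
area $O(g^2t)$. So both derivatives have Weil--Petersson norm at most
$g^Ct^{-1/2}$. We may instead spread the deformation over the cylinders
together with the standard collars. The annulus so formed about $\alpha$ has
modulus at least $e^{-Cg}/\ell_\alpha$, and this bounds both norms by $e^{Cg}$.
The square $(x,t)\mapsto X_{x,t}$ therefore has area at most
\[
 \int_0^1\min\{g^C/t,\,e^{Cg}\}\,dt\leq g^C.
\]

Let $p$ run along the geodesic from $O_P$ to $X_{0,1}$, then along the top of
the square to $X_{1,1}$, and then down to $X_{1,0}=X$. Both ends of the
geodesic are within $Cg$ of the point where $P$ is pinched, by
\eqref{eq:pinch}. Thus $p$ has length at most $g^C$. The bound on
$\ell_\gamma$ holds on the square, and on the geodesic by convexity.

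The geodesic and the side $x=0$ are fixed by $\iota_P$, so
$\vartheta_\gamma$ vanishes on them. The side $t=0$ has velocity
$\sum_\alpha(\tau_\alpha/\ell_\alpha)V_\alpha$, and there
$|\vartheta_\gamma|\leq g^C$ by Proposition~\ref{prop:duality}. Stokes' theorem
on the square completes the proof.
\end{proof}

\subsection{Closing a path by an integral twist}

For $\sigma\subset P$ and $n\in\Z^\sigma$, write
$T^n=\prod_{\alpha\in\sigma}T_\alpha^{n_\alpha}$.

\begin{lemma}\label{lem:closing}
Let $p$ join $O_P$ to $T^nO_P$ and have Weil--Petersson length $L$. If
$\gamma\in\sigma$ is short along $p$, then
\[
 \Bigl|n_\gamma-\int_p\vartheta_\gamma\Bigr|\leq C(L+\sqrt g)^2.
\]
\end{lemma}

\begin{proof}
Let $O_\delta$ have zero twists and all $P$-lengths equal to $\delta<1/25$.
Form a second path from $O_P$ to $T^nO_P$ in three steps. Follow the geodesic
to $O_\delta$, flow along $\sum n_\alpha V_\alpha$ for unit time, and return
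along the $T^n$-image of the geodesic.

The first and last steps have length $O(\sqrt g)$ by \eqref{eq:pinch}. Their
contributions to the integral of $\vartheta_\gamma$ cancel, by invariance. As
$\delta\to0$, the length of the middle step tends to zero, and its contribution
tends to $n_\gamma$ by Proposition~\ref{prop:duality}. Apply \eqref{eq:stokes}
to the loop formed by the two paths.
\end{proof}

\subsection{The count}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $p$ be an $A$-tame path from $X\in D_P$ to $X'\in\psi D_{P'}$. Let
$\sigma$ be the set of curves of length at most $1/25$ along all of $p$. Then
$\sigma\subset P\cap\psi P'$. There are at most $2^{3g}$ possibilities for
$\sigma$, and we fix one.

Every curve outside $\sigma$ has length at least $1/(100A)$ along $p$. In the
first case of (T1), this follows from the Lipschitz bound for $\log\ell$. In
the second case, $\|\nabla\sqrt\ell\|\leq1$ gives the better bound $1/100$.
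Hence a simple geodesic disjoint from $\sigma$ stays where the injectivity
radius is at least $c/A$, and at least $c$ in the second case. Along $p$, its
length changes by a factor of at most $CA$. This is immediate in the first
case and follows from \eqref{eq:first} in the second.

Consider the curves $\alpha,\beta_\alpha$ for $\alpha\in P\setminus\sigma$, and
the curves $\psi\alpha',\psi\beta_{\alpha'}$ for $\alpha'\in P'$ with
$\psi\alpha'\notin\sigma$. All are disjoint from $\sigma$. By \eqref{eq:dual}
and the preceding paragraph, all have length at most $(gA)^C$ on $X$. Cut them
into arcs shorter than the injectivity radius. Two such arcs meet at most
once, so all their intersection numbers are at most $(gA)^C$.

Each dual curve meets at most four others. The curves $\psi\alpha'$ and
$\psi\beta_{\alpha'}$ under consideration therefore split into six multicurves.
We bound their Dehn--Thurston coordinates relative to $P$ \cite{PH}. At a curve
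of $\sigma$, both coordinates vanish. At any other $\alpha\in P$, the twisting
coordinate is bounded by a constant times the total intersection number with
$P\cup\beta_\alpha$. So all coordinates are at most $(gA)^C$. Allowing $(3g)!$
labelings, there are at most $(gA)^{Cg}$ possibilities for the indexed family
\[
 (\psi\alpha')_{\alpha'\in P'},\qquad
 (\psi\beta_{\alpha'})_{\psi\alpha'\notin\sigma}.
\]

A mapping class preserving each oriented curve of a pants decomposition is a
multitwist. If it also fixes a dual curve, the corresponding exponent is zero.
Thus, after $2^{3g}$ further choices, $\psi$ is determined up to left
multiplication by $T^n$ with $n\in\Z^\sigma$.

Suppose that both $\psi$ and $T^n\psi$ arise from $A$-tame paths with this
$\sigma$. Extend each path at both ends using Lemma~\ref{lem:reference}. We
obtain paths from $O_P$ to $\psi O_{P'}$ and to $T^n\psi O_{P'}$. They have
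Weil--Petersson length at most $(gA)^C$. Each $\gamma\in\sigma$ is short along
them, and the integrals of $\vartheta_\gamma$ are at most $(gA)^C$. Concatenate
the reverse of the first with the second, translate by $\psi^{-1}$, and apply
Lemma~\ref{lem:closing} for $P'$. This gives $|n_\gamma|\leq(gA)^C$ for all
$\gamma\in\sigma$. At most $(gA)^{Cg}$ vectors $n$ remain.
\end{proof}

\section{Integrating the twisting over the base}\label{sec:flux}

Fix a family over $Y$, with classifying map $F$. Define
\[
 \widehat Y=\{(z,\gamma):z\in\HH,\ \ell_\gamma(F(z))<1/10\}/\Pi.
\]
The projection $\widehat Y\to Y$ is a local homeomorphism whose fibers have at
most $3g-3$ points. In the pulled-back metric, $\widehat Y$ has area at most
$6\pi N$. The function $h(z,\gamma)=h_\gamma(F(z))$ descends to $\widehat Y$.
The Schwarz lemma and \eqref{eq:levi} give
\begin{equation}\label{eq:h}
 h>10,\qquad |\nabla h|\leq h,\qquad -Cg\leq\Delta h\leq0.
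\end{equation}

\subsection{Energy between two levels}

\begin{lemma}\label{lem:flux}
For all $T\geq20$ and $U>0$,
\[
 \int_{\{T<h<T+U\}}|\nabla h|^2\leq CNU.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be the piecewise linear function that vanishes outside $[11,T+U]$,
equals $1$ on $[12,T]$, and is linear on the two remaining intervals. Let
$\eta_j$ be compactly supported cutoffs on $Y$ increasing to $1$, with
$|\nabla\eta_j|\leq1$. Then $\eta_j\zeta(h)$ has compact support in
$\widehat Y$, and
\[
 0\leq-\int\eta_j\zeta(h)\Delta h
 =\int\eta_j\zeta'(h)|\nabla h|^2+\int\zeta(h)\langle\nabla\eta_j,\nabla h\rangle.
\]
We have $|\nabla h|\leq T+U$ on the support of $\zeta(h)$, and the area is
finite. So the last integral tends to zero. It follows that
\[
 \frac1U\int_{\{T<h<T+U\}}|\nabla h|^2
 \leq\int_{\{11<h<12\}}|\nabla h|^2\leq144\cdot6\pi N.\qedhere
\]
\end{proof}

\subsection{A pointwise bound}

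\begin{proposition}\label{prop:gradient}
Suppose that the unit disc is holomorphically embedded in $Y$. Lift it to
$\HH$, and let $\gamma$ be short at its center. Then $h=h_\gamma\circ F$
satisfies $|\nabla h(0)|\leq CN$ in the Euclidean coordinate of the disc.
\end{proposition}

\begin{proof}
If $h(0)<60$, use the Lipschitz bound for $\log h$. Otherwise $h\geq20$ on
$\{|z|\leq1/2\}$, and this smaller disc embeds in $\widehat Y$. By \eqref{eq:h}
and the Schwarz lemma, the Euclidean Laplacian of $h$ is $O(g)$ there.
Subtracting a Newtonian potential, write $h=v+w$ with $v$ harmonic and
$|w|+|\nabla w|\leq Cg$.

Put $M=|\nabla v(0)|$. We may assume that $M\geq80\sup|w|$. On the circle
$|z|=r\in[1/4,1/3]$, the function $v-v(0)$ has mean zero and first Fourier term
of amplitude $Mr$. Its maximum is therefore at least $Mr/4\geq M/16$, and its
minimum is at most $-M/16$. So $h$ takes every value of
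\[
 I=[v(0)-M/20,\ v(0)+M/20]
\]
on each of these circles. In particular $I\subset[20,\infty)$. Apply
Cauchy--Schwarz on each circle and integrate in $r$. The Dirichlet integral of
$h$ over $\{h\in\operatorname{int}I\}$ is at least $cM^2$. It is conformally
invariant, so Lemma~\ref{lem:flux} bounds it by $CNM$. Hence $M\leq CN$.
\end{proof}

\section{Crossing long annuli}\label{sec:annuli}

Let $\{x+it:0<t<m\}/\Z$, with $m\geq4$, be a conformally embedded annulus in
$Y$. Regard $F$ as a map on the strip, so that $F(z+1)=\phi F(z)$ for some
$\phi\in\Mod_g$. Put $\hat t=\min\{t,m-t\}$ and $F_x=\partial F/\partial x$.
The Schwarz lemma on the strip gives
\begin{equation}\label{eq:speed}
 \|F_x\|_T\leq2/\hat t,\qquad \|F_x\|\leq C\sqrt g/\hat t.
\end{equation}
The same bounds hold for the vertical derivative. Their integrals grow like
$\log m$, so they must be improved.

\subsection{Almost fixed points}

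\begin{lemma}\label{lem:fixed}
There is a universal $C_0$ such that, if
$d_T(X,\phi X)\leq\delta\leq g^{-C_0}$, then $\phi$ fixes a point $Z$ of the
Weil--Petersson completion with $d_{\WP}(X,Z)\leq g^C\sqrt\delta$.
\end{lemma}

\begin{proof}
Suppose that $\phi$ has a pseudo-Anosov component, with return time
$j\leq2g-2$ and dilatation $\lambda$. Growth of lengths under iteration gives
$j\delta\geq\log\lambda$, whereas $\log\lambda\geq c/g$ by Penner \cite{Pen}.
This is impossible for large $C_0$. So some power of $\phi$ is a multitwist.
Its support $\Sigma$, possibly empty, is $\phi$-invariant.

Let $R$ be a component of the complement of $\Sigma$, viewed as a punctured
surface. The first return map of $\phi$ to $R$ has finite order, which is
$O(g)$ by the Riemann--Hurwitz formula. Hence $\phi^{k_R}$ preserves $R$ and is
trivial on it for some $1\leq k_R\leq Cg^2$.

We next show that the curves of $\Sigma$ are very short. Let
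$\gamma\in\Sigma$ have length $\ell$ on $X$, let $R,R'$ be the adjacent
components, and put $k=k_Rk_{R'}$. Then $\phi^k$ is trivial on $R$ and $R'$ and
twists a nonzero integer number $a$ of times about $\gamma$. Represent it by a
$K$-quasiconformal self-map of $X$ with $\log K\leq k\delta$.

Choose a lift of $\gamma$ with endpoints $0,\infty$. A suitable lift $f$ of
the map fixes the limit set of the adjacent lift of $R$, and multiplies that
of $R'$ by $e^{\pm a\ell}$. Normalize so that the first limit set contains
$-1$. The second is invariant under multiplication by $e^\ell$. It therefore
contains a point $u>0$ such that $1$ lies between $u$ and $f(u)$.

Extend $f$ to the sphere by reflection. It fixes $0,-1,\infty$, so by
Teichm\"uller's displacement theorem it moves $u$ by at most $\log K$ in the
hyperbolic metric of $\CC\setminus\{0,-1\}$. The density of that metric is
bounded below on $\{e^{-1}\leq|z|\leq e\}$. Thus
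$c\min\{1,\ell\}\leq k\delta$, and $\ell\leq Cg^4\delta$ if $C_0$ is large.

Let $X_\Sigma$ be the nearest point to $X$ in the closed stratum of $\Sigma$.
By \eqref{eq:pinch}, its distance from $X$ is at most $g^C\sqrt\delta$. The
nearest point projection is $\phi$-equivariant and $1$-Lipschitz, so $\phi$
moves $X_\Sigma$ by at most $C\sqrt g\,\delta$. In the product decomposition of
the stratum, the $R$-coordinate of $\phi^jX_\Sigma$ depends only on $j$ modulo
$k_R$. The orbit of $X_\Sigma$ therefore has diameter at most $g^C\delta$. Take
$Z$ to be its circumcenter.
\end{proof}

\subsection{Decay of the Weil--Petersson speed}

\begin{proposition}\label{prop:decay}
If $\hat t\geq1$, then
\[
 \|F_x(x+it)\|\leq g^C\bigl(\hat t^{-3/2}+m^{-1}\bigr).
\]
\end{proposition}

\begin{proof}
By symmetry, assume that $t\leq m/2$. By \eqref{eq:speed}, we may also assume
that $4g^{C_0}\leq t\leq m/3$. At height $t/2$, the Teichm\"uller displacement
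of $\phi$ is at most $4/t$. Let $Z$ be the fixed point given by
Lemma~\ref{lem:fixed} for $F(it/2)$, and put $u=d_{\WP}(F,Z)$. This function is
$1$-periodic, and $u\leq g^Ct^{-1/2}$ at height $t/2$.

A holomorphic map to a K\"ahler manifold is harmonic. Nonpositive curvature
therefore gives, in the sense of distributions,
\begin{equation}\label{eq:subharmonic}
 \Delta u\geq0,\qquad\Delta(u^2)\geq4\|F_x\|^2,\qquad\Delta\|F_x\|^2\geq0.
\end{equation}
If $Z$ is a boundary point, the first two inequalities follow by approximating
it with points of $\T_g$.

The maximum of $u$ on a horizontal line is a convex function of the height. By
\eqref{eq:speed}, its slope is at most $C\sqrt g/m$ on $[m/2,3m/4]$, and hence
at every smaller height. So between heights $t/2$ and $3t/2$ we have
\[
 u\leq\eta:=g^C(t^{-1/2}+t/m).
\]
Test the second inequality in \eqref{eq:subharmonic} against a cutoff on the
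disc of radius $t/2$ about $x+it$. The integral of $\|F_x\|^2$ over the disc of
radius $t/4$ is at most $C\eta^2$. The third inequality and the mean value
property now give $\|F_x(x+it)\|\leq C\eta/t$.
\end{proof}

\subsection{Twisting along a crossing}

\begin{lemma}\label{lem:crossing}
Let $p$ be the image under $F$ of a vertical segment on which
$\hat t\geq10g$. If $\ell_\gamma\leq1/25$ along $p$, then
$|\int_p\vartheta_\gamma|\leq CgN$.
\end{lemma}

\begin{proof}
Take the segment to be $\{it:t_1\leq t\leq t_2\}$. By \eqref{eq:speed},
$\ell_\gamma(F(x+it))\leq2/25$ for $0\leq x\leq3g$ and $t_1\leq t\leq t_2$. The
$3g-2$ curves $\phi^{-j}\gamma$, $0\leq j\leq3g-3$, are thus short on one
surface, and two of them coincide. Hence $h=h_\gamma\circ F$ has a period
$k\leq3g-3$ in $x$, and $\gamma$ is short on the whole horizontal band. Put
\[
 I(x)=\int_{t_1}^{t_2}\partial_xh(x+it)\,dt.
\]
Then $\int_p\vartheta_\gamma=-\pi I(0)$, and $I$ has mean zero over a period.
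Moreover,
\[
 I'(x)=\int_{t_1}^{t_2}\Delta h\,dt-\bigl[\partial_th\bigr]_{t_1}^{t_2},
\]
with the Euclidean Laplacian. By \eqref{eq:levi} and \eqref{eq:speed},
$|\Delta h|\leq Cg\hat t^{-2}$. Euclidean discs of radius $1/2$ embed in the
annulus, so Proposition~\ref{prop:gradient} gives $|\partial_th|\leq CN$. Thus
$|I'|\leq CN$ and $|I(0)|\leq CkN$.
\end{proof}

\subsection{The graph}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Consider the closed geodesics of $Y$ below a small universal length. Their
standard collars are disjoint annuli $\{0<t<m\}/\Z$ with $m\geq4$, and there are
$O(\chi)$ of them. Remove the part $\{1<t<m-1\}$ of each collar, and a horoball
of boundary length $1$ at each cusp. What remains is a compact surface of
uniformly bounded geometry and area at most $2\pi\chi$. Triangulate it with
$O(\chi)$ edges of bounded length, including the points $i$ and $i(m-1)$ of
each collar among the vertices. Let $G$ be the one-skeleton together with the
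vertical arcs from $i$ to $i(m-1)$.

An edge of the triangulation has an image of bounded Teichm\"uller length. Each
of its points is the center of an embedded disc of radius $c$, so
Proposition~\ref{prop:gradient} gives (T2) with $A=CN$.

It remains to subdivide the vertical arcs. Fix $t_0=g^{C_1}\geq10g$, with
$C_1$ large and universal. If $m\leq4t_0^2$, the image of the whole arc has
Teichm\"uller length $O(\log g)$ by \eqref{eq:speed}. Its twisting integrals
are at most $CNm$ by Proposition~\ref{prop:gradient}.

If $m>4t_0^2$, cut the arc at the heights
\[
 t_0,\qquad m/t_0,\qquad m-m/t_0,\qquad m-t_0.
\]
The first, third and fifth pieces have images of Teichm\"uller length
$O(\log t_0)$. By Proposition~\ref{prop:decay}, the images of the second and
fourth have Weil--Petersson length at most
$g^C(2t_0^{-1/2}+t_0^{-1})$. This is at most $1/10$ for large $C_1$. Condition
(T2) follows from Proposition~\ref{prop:gradient} for the two outer pieces, and
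from Lemma~\ref{lem:crossing} for the other three. Every edge is therefore
$N^C$-tame. The subdivision depends only on $Y$ and $g$.
\end{proof}

\section{Proof of the counting theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Take $G$ from Theorem~\ref{thm:graph}, and lift a maximal tree to $\HH$. Let
$\tilde v$ be the resulting lift of a vertex $v$. If $e$ is an edge from $v$ to
$w$, its lift starting at $\tilde v$ ends at $a_e\tilde w$ for some
$a_e\in\Pi$. These elements generate $\Pi$, and $a_e=1$ on the tree.

Given a family, choose $P_v$ and $u_v\in\Mod_g$ with
$F(\tilde v)\in u_vD_{P_v}$, and put
\[
 \psi_e=u_v^{-1}\rho(a_e)u_w.
\]
An $N^C$-tame path joins $D_{P_v}$ to $\psi_eD_{P_w}$. There are at most
$g^{Cg}$ choices for each $P_v$. Once these are made, Theorem~\ref{thm:count}
leaves at most $N^{Cg}$ choices for each $\psi_e$. So there are at most
$N^{Cg\chi}=N^{CN}$ lists $(P_v,\psi_e)$.

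Conjugate $\rho$ so that $u_v=1$ at one chosen vertex. The tree edges then
determine all the $u_v$, and the other edges determine $\rho$. By rigidity,
$\Sh(Y,g)\leq N^{CN}$.

The set of admissible lists depends only on $g$, $\chi$ and the abstract graph.
Up to homeomorphism, the pair $(Y,G)$ is a ribbon graph with $O(\chi)$ edges
and a choice of punctured faces. There are at most $(C\chi)^{C\chi}\leq N^{CN}$
of these. This proves the assertion about topological types.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Write $g=3k+j$ with $k\geq2$ and $j\in\{0,1,2\}$. Fix a $(2k+1)$-cycle $a$ in
the symmetric group on $2k+1$ letters. By Boccara's formula \cite{Boc}, exactly
$(2k)!/(k+1)$ full cycles $b$ have the property that $ab$ is a full cycle. Each
pair $(a,b)$ defines a dessin of genus $k$ with one black vertex, one white
vertex and one face. Each dessin arises at most $2k+1$ times.

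Attach $2j$ pendant edges to the black vertex. Deleting the leaves recovers the
original dessin. We obtain at least $(2k)!/(Cg^2)$ nonisomorphic pairs $(E,f)$
with the following properties. The curve $E$ has genus $k$. The map
$f:E\to\mathbb P^1$ has odd degree $d=2k+1+2j$, is unramified outside
$\{0,1,\infty\}$, and has a single pole $P_\infty$.

Let $\theta:Y\to\CC\setminus\{0,1\}$ be nonconstant. The equation
\[
 w^2=f(x)-\theta(y),\qquad(x,y)\in E\times Y,
\]
defines a double cover of $E\times Y$. Its fiber over $y$ is branched at
$P_\infty$ and at the $d$ distinct points of $f^{-1}(\theta(y))$. It is
therefore a family of smooth curves of genus $2k-1+(d+1)/2=g$.

This family is non-isotrivial. Indeed, a fixed curve has finitely many
involutions, which give finitely many branch divisors on $E$, whereas
$f^{-1}(\theta(y))$ takes infinitely many values.

An involution of a family over $Y$ is determined by its restriction to one
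fiber, so there are at most $84(g-1)$ of them. The family together with its
covering involution determines $(E,f)$. To see this, note that an isomorphism
$E\times Y\to E'\times Y$ over $Y$ is induced by a single isomorphism
$E\to E'$, since $k\geq2$. If it matches the branch loci, it carries $f$ to
$f'$. Consequently,
\[
 \Sh(Y,g)\geq\frac{(2k)!}{Cg^3},
\]
and Stirling's formula gives $\log\Sh(Y,g)\geq\frac23g\log g-Cg$.
\end{proof}

\end{document}
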